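# Tight Space Bounds for Approximating Distances in Dynamic Streams

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to polylogarithmic factors, the space needed to approximate shortest-path distances in one pass over a stream of edge insertions and deletions. Approximating the distance between two fixed vertices of an unweighted $n$-vertex graph within a factor $t$ requires $\Omega(n^2/(t^{3/2}\log n))$ bits. For every constant $t$, it requires $\Omega(n^2)$ bits.

This matches the spanner algorithm of Filtser, Kapralov and Nouri (SODA 2021) for all $t$, and proves their conjecture that near-linear space forces stretch $n^{2/3-o(1)}$. The conjecture concerned linear sketches that output a spanner. Our bound holds for arbitrary randomized algorithms that output a single distance, on streams of length $O(n^2)$ in which the graph is always simple.

## 1. Introduction

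A basic question about graph streams is which problems become harder when edges can be deleted. Deletions cost only polylogarithmic factors for connectivity [AGM12], spectral sparsification [KLMMS14] and vertex connectivity [AS23]. They cost polynomial factors for approximate matching [AKLY16]. When Assadi and Shah [AS23] settled vertex connectivity, they pointed to shortest paths as a case where a separation was only conjectured. We prove this separation and determine its size.

**Model.** A *dynamic stream* starts from the empty graph on $n$ known vertices, and inserts absent edges or deletes present ones. Two terminals $z_0,z_1$ are fixed in advance. A *$t$-approximation algorithm* reads the stream once. With probability at least $2/3$, it outputs a value between $\operatorname{dist}(z_0,z_1)$ and $t\cdot\operatorname{dist}(z_0,z_1)$, where the distance is taken in the final graph.

The algorithm uses $s$ bits if it has at most $2^s$ memory states. Its random seed and its computation are free. A linear sketch of $s$ bits is a special case, and an algorithm that outputs a $t$-spanner gives a $t$-approximation. Logarithms are base 2, and a tilde hides factors polylogarithmic in $n$.

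### 1.1 Previous results

Without deletions, the greedy spanner gives stretch $2k-1$ in $\tilde O(n^{1+1/k})$ space, and hence stretch $O(\log n)$ in $\tilde O(n)$ space. With deletions and two passes, stretch $2^k$ is possible in $\tilde O(n^{1+1/k})$ space [KW14].

With deletions and one pass, the best algorithm is due to Filtser, Kapralov and Nouri [FKN21]. For $0\le\alpha\le1$ and final graphs with at most $m$ edges, it uses $\tilde O(n^{1+\alpha})$ bits and outputs a spanner of stretch
$$\tilde O\big(\min\{n^{\frac23(1-\alpha)},\ \sqrt m\,n^{-\alpha}\}\big).$$
They suggested that their tradeoff is close to optimal, and made the following conjecture.

> **Conjecture** [FKN21, Conjecture 1]. Any linear sketch from which one can recover an $n^{2/3-\Omega(1)}$-spanner with probability at least $0.9$ requires $n^{1+\Omega(1)}$ space.

Matching lower bounds were known for two restricted families of linear sketches:

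- Chen, Khanna and Li [CKL22] treated sketches in which each measurement involves the edges at a single vertex. Their result is for weighted graphs with bounded weight ratio, and for $\alpha<1/10$.
- Assadi, Kapralov and Yu [AKY23] treated sketches built from random Gaussian projections.

To my knowledge, the best lower bound for general algorithms was the insertion-only bound $n^{1+\Omega(1/t)}$ [FKMSZ08]. That bound does not exclude stretch $O(\log n)$ in $\tilde O(n)$ space.

### 1.2 New results

**Theorem 1.** Let $t\ge1$ and $n\le m\le\binom n2$, and put
$$\kappa=\min\Big\{\frac{n}{t^{3/2}},\ \frac{\sqrt m}{t},\ \frac mn\Big\}.$$
Every $t$-approximation algorithm for dynamic streams whose final graph has at most $m$ edges uses
$$\Omega\Big(n+\frac{n\kappa}{\log(2+\kappa)}\Big)$$
bits. In particular, with no restriction on the number of edges, it uses $\Omega(n^2/(t^{3/2}\log n))$ bits.

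**Theorem 2.** With no restriction on the number of edges, every $t$-approximation algorithm uses $\Omega(n^2/t^2)$ bits. Thus, for every constant $t$, storing the adjacency matrix is optimal up to a constant factor.

Both theorems hold for streams of length $O(n^2)$. Combining Theorem 1 with the algorithm of [FKN21], and with sparse recovery of the whole final graph in $\tilde O(m)$ bits, gives the complete tradeoff.

**Corollary 3.** For $n\le m\le\binom n2$, the one-pass space complexity of $t$-approximating one distance, and of computing a $t$-spanner, is
$$\tilde\Theta\Big(n+\min\Big\{\frac{n^2}{t^{3/2}},\ \frac{n\sqrt m}{t},\ m\Big\}\Big).$$
On general graphs, stretch $n^{2/3-\varepsilon}$ requires $\Omega(n^{1+3\varepsilon/2}/\log n)$ bits, so the conjecture is true.

The proofs do not use reductions from streaming algorithms to linear sketches [LNW14, JLY26]. Such reductions can fail when the graph must stay simple throughout the stream [KP20].

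### 1.3 Outline of the proof

We insert a uniformly random graph. We then delete nearly everything outside a chain of $L\approx t$ layers running from a vertex $u$ to a vertex $v$, but leave the pair $e=uv$ untouched. A $t$-approximation reveals whether $e$ is an edge. We show that a small memory state cannot reveal this, even together with all the deleted edges.

**Splitting the edge (Section 4).** Divide the vertices into blocks of size about $d$, where $d$ exceeds $s/n$ by a logarithmic factor. For each block we construct a hybrid distribution in which $u$ and $v$ hold nearly independent values of $e$, and the inconsistency is hidden inside that block. An entropy argument shows that any two hybrids are close once the edges spanned by their two blocks are hidden.

**Moving the inconsistency (Section 5).** If the inconsistency is in the first layer, the algorithm must report $v$'s value of $e$. If it is in the last layer, the algorithm must report $u$'s value. We prove a general lemma that moves it across $L$ layers of $w$ blocks each, where the part of the error that grows with $L$ is only $O(\sqrt L/w)$.

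Taking $w\approx\sqrt L$ gives a contradiction whenever about $L^{3/2}d$ vertices are available. This accounts for the exponent $3/2$.

**Related ideas.** The layered graph is a variant of the candidate hard instance of [FKN21]. Dark and Konrad [DK20] used a two-party game in which the second player deletes edges of the first. Chen, Chen and Yang [CCY26] recently bounded the dimension of linear sketches for weighted spectral sparsification. They use a separate anchor clique and move a star from block to block; our reservoir and Section 3 are entropy counterparts of these devices. We also use conditionally independent copies as in [ZY98], averaging over the amount of conditioning as in [RT12], and an argument modelled on the Markov type 2 property of Hilbert space [Bal92].

## 2. Setup

For convenience, the vertex set is $V\cup\{z_0,z_1\}$ with $|V|=n$. By taking the median of constantly many runs, we assume that the algorithm succeeds with probability at least $0.9$. These changes affect only constants. We may also assume that the seed takes finitely many values.

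The bound $s=\Omega(n)$ follows from the one-way communication complexity of Index. Alice inserts $z_0i$ for each $i$ in her subset of $V$, and Bob inserts $jz_1$ for his index $j$. The distance is then $2$ or $\infty$.

### 2.1 The memory state

Let $X\in\{0,1\}^{\binom V2}$ be a uniformly random graph, and let $\pi$ be an independent uniform permutation of $V$. Insert the edges of $\pi X$ in lexicographic order, and put
$$M=(\pi,\ \text{seed},\ \text{resulting memory state}).$$
Then $I(X;M)\le s$.

For a permutation $\tau$ of $V$, replacing $(X,\pi)$ by $(\tau X,\pi\tau^{-1})$ preserves the joint law and changes $M$ by a bijection. Hence entropies involving $M$ and coordinates of $X$ are unchanged when the vertices are relabelled. We call this property *symmetry*.

Fix an integer $d\ge2$ with $4d+2\le n/2$, and define
$$\delta=\frac{20s}{nd}.$$
Choose $q=\lfloor n/(8d+4)\rfloor$ disjoint sets $R_1,\dots,R_q\subset V$ of size $4d+2$. The remaining vertices of $V$, at least $n/2$ of them, are *free*. Put
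$$R=\bigcup_i\binom{R_i}2,\qquad E=\binom V2\setminus R.$$
We call $R$ the *reservoir*. Its edges will never be deleted. Fix two free vertices $u,v$, and let $e=uv$.

**Lemma 4 (decoding).** Let $F$ be a set of pairs of free vertices such that $u$ and $v$ are at distance more than $3t$ in the graph $F$. If the number of final edges is restricted, assume also that $|F|+|R|+3\le m$. Then some function of $(M,X_{E\setminus(F\cup\{e\})})$ equals $X_e$ with probability at least $0.9$.

*Proof.* Continue the stream as follows. Delete $\pi f$ for every $f\in E\setminus(F\cup\{e\})$ with $X_f=1$. Then insert $z_0\pi(u)$ and $z_1\pi(v)$. The given data suffice to simulate the algorithm on this continuation. The final distance is $3$ if $X_e=1$, and more than $3t$ otherwise. Answer $1$ exactly when the output is at most $3t$. ∎

### 2.2 Small cliques have nearly full entropy

For a set $K$ of free vertices, define
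$$Y_K=\big(M,\ X_{E\setminus\binom K2}\big),\qquad g(|K|)=\binom{|K|}2-H\big(X_{\binom K2}\mid Y_K\big).$$
By symmetry, $g$ depends only on $|K|$.

**Lemma 5.**

(a) For $0\le j\le4d+2$, we have $0\le g(j)\le\delta d^2/2$.

(b) If $d<|K|\le4d+2$ and $S\subseteq\binom K2$, then $H(X_S\mid Y_K)\ge(1-\delta)|S|$.

*Proof.* (a) Nonnegativity is clear. Let $K_0$ be a set of $j$ free vertices, and choose $j$-sets $K_i\subseteq R_i$ for $1\le i\le q$. Let $Z$ consist of $M$ and all coordinates of $X$ outside $\bigcup_{i=0}^q\binom{K_i}2$. Subadditivity and $I(X;M)\le s$ give
$$\sum_{i=0}^qH\big(X_{\binom{K_i}2}\mid Z\big)\ge(q+1)\binom j2-s.$$
The summands are equal by symmetry, and $Y_{K_0}$ is a function of $Z$. Hence
$$g(j)\le\frac{s}{q+1}\le\frac{10sd}{n}=\frac{\delta d^2}2.$$

(b) A uniformly permuted copy of $S$ inside $K$ contains each pair with probability $|S|/\binom{|K|}2$. Shearer's inequality and symmetry give
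$$H(X_S\mid Y_K)\ge|S|\Big(1-g(|K|)\Big/\binom{|K|}2\Big).$$
Now use (a) and $\binom{|K|}2\ge d^2/2$. ∎

From now on we use only the coordinates in $E$, and write $X$ for $X_E$.

## 3. Proof of Theorem 2

This short argument already gives a polynomial separation from insertion-only streams. It is not needed for Theorem 1.

For $S\subseteq E$, let
$$\Delta(S)=|S|-H(X_S\mid M,X_{E\setminus S})=|S|-H(X\mid M)+H(X_{E\setminus S}\mid M).$$
The second expression shows that $\Delta$ is monotone and submodular. Write unions by juxtaposition, and set
$$\Delta(A\mid S)=\Delta(AS)-\Delta(S),\qquad \iota(A;B\mid S)=\Delta(A\mid S)-\Delta(A\mid BS).$$
Like mutual information, $\iota$ is nonnegative and symmetric, and it obeys the chain rule. Rearranging $\Delta(SAe)+\Delta(SBe)\ge\Delta(SAB)+\Delta(Se)$ gives
$$\Delta(e\mid S)\le\Delta(e\mid SA)+\Delta(e\mid SB)+\iota(A;B\mid S).\tag{1}$$

Let $L=\lceil3t\rceil$ and $d=\lfloor n/(10L)\rfloor$. If $d<2$, the bound $s=\Omega(n)$ suffices. Otherwise, Lemma 5(a) gives an integer $d'\in[d,2d)$ with $g(d'+1)-g(d')\le\delta d/2$.

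Among the free vertices other than $u,v$, choose layers $V_0,\dots,V_L$ of size $d'$ and, for each $0\le i<L$, a list of $d$ spare vertices. All these sets are disjoint. For $j=(j_0,\dots,j_{L-1})$, let $G_j$ consist of:

- all pairs inside each layer;
- for each $i$, all pairs joining the first $j_i$ vertices of list $i$ to $V_i\cup V_{i+1}$.

Choose the $j_i$ independently and uniformly from $\{0,\dots,d-1\}$. Let $P_i$ and $Q_i$ be the sets of pairs joining $V_i$ to $u$ and to $v$, respectively.

Submodularity and Lemma 5(b), with $K=V_i\cup\{u,v\}$, give
$$\Delta(e\mid G_jP_iQ_i)\le1-H(X_e\mid Y_K)\le\delta.$$
Apply (1) with $S=G_jP_0Q_{i+1}$, $A=Q_i$ and $B=P_{i+1}$. By submodularity and the chain rule,
$$\Delta(e\mid G_jP_0Q_{i+1})\le\Delta(e\mid G_jP_0Q_i)+\delta+\iota(P_0P_{i+1};Q_iQ_{i+1}\mid G_j).$$

Exchange $v$ with the next unused vertex of list $i$. By symmetry, the last term equals the decrease in $\Delta(P_0P_{i+1}\mid G_j)$ when $j_i$ increases by one. Its average over $j_i$ therefore telescopes, and is at most
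$$\frac1d\Big[\Delta\Big(P_0\,\Big|\,\tbinom{V_0}2\Big)+\Delta\Big(P_{i+1}\,\Big|\,\tbinom{V_{i+1}}2\Big)\Big]=\frac2d\big(g(d'+1)-g(d')\big)\le\delta.$$

Summing over $i$, we find a $j$ for which $F=G_jP_0Q_L$ satisfies $\Delta(e\mid F)\le(2L+1)\delta$. On the other hand, Lemma 4 and Fano's inequality give
$$\Delta(e\mid F)=1-H(X_e\mid M,X_{E\setminus(F\cup\{e\})})>\tfrac12.$$
Thus $\delta=\Omega(1/L)$, and $s=\Omega(nd/L)=\Omega(n^2/t^2)$. ∎

## 4. Splitting an edge

For a set $K$ of free vertices, the *$K$-resampling* $X^*$ of $X$ is a conditionally independent copy of $X$ given $Y_K$. Thus $X^*$ agrees with $X$ outside $\binom K2$, and $(M,X,X^*)$ has the same law as $(M,X^*,X)$.

Given $K^+\supseteq K$ and $T\subseteq K$, let $\sigma_T$ be the restriction of $X$ to the pairs in $\binom{K^+}2$ that meet $T$. Define $\sigma_T^*$ in the same way from $X^*$. The next lemma says that the star of $u$ in one copy is nearly independent of the star of $v$ in the other.

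**Lemma 6.** There is an integer $D\in[2d+2,4d+2]$ with the following property. If $\{u,v\}\subset K\subset K^+$ are sets of free vertices with $|K|=d+2$ and $|K^+|=D$, then
$$I(\sigma_{\{u\}};\sigma^*_{\{v\}}\mid Y_{K^+})\le18\,\delta\log d.$$

*Proof.* We choose $D$ at the end. Write $Z=Y_{K^+}$, which is a function of $Y_K$. For disjoint $T,U\subseteq K$ of sizes $k,l$, put
$$\Phi(k,l)=I(\sigma_T;\sigma_U^*\mid Z).$$
By symmetry this depends only on $k$ and $l$. Exchanging the two copies shows that $\Phi(k,l)=\Phi(l,k)$. We will show that $\Phi$ is never large, and that doubling both arguments nearly quadruples it.

*Step 1: an upper bound.* Split $\sigma_T$ into $\sigma^{\rm in}$, indexed by pairs inside $K$, and the remainder $\sigma^{\rm out}$. Write $|\cdot|$ for the number of bits.

The bits $\sigma^{\rm out}$ are also coordinates of $X^*$, and their indices are disjoint from those of $\sigma_U^*$. Given $Z$, the entropy of $X^*$ on $\binom{K^+}2$ is $\binom D2-g(D)$. The chain rule therefore gives
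$$H(\sigma^{\rm out}\mid Z,\sigma_U^*)\ge|\sigma^{\rm out}|-g(D).$$
By conditional independence of the copies,
$$H(\sigma^{\rm in}\mid Z,\sigma_U^*,\sigma^{\rm out})\ge H(\sigma^{\rm in}\mid Y_K)\ge|\sigma^{\rm in}|-g(d+2).$$
Since $H(\sigma_T\mid Z)\le|\sigma_T|$, we obtain
$$\Phi(k,l)\le g(D)+g(d+2)\le\delta d^2.\tag{2}$$

*Step 2: doubling.* Let $T,T',U\subseteq K$ be disjoint, of sizes $k,k,l$. The chain rule gives
$$\Phi(2k,l)=2\Phi(k,l)+I(\sigma_T;\sigma_{T'}\mid Z,\sigma_U^*)-I(\sigma_T;\sigma_{T'}\mid Z).\tag{3}$$
Both $\sigma_T$ and $\sigma_{T'}$ contain the $k^2$ bits $X_{T\times T'}$. By conditional independence and Lemma 5(b),
$$I(\sigma_T;\sigma_{T'}\mid Z,\sigma_U^*)\ge H(X_{T\times T'}\mid Z,\sigma_U^*)\ge H(X_{T\times T'}\mid Y_K)\ge(1-\delta)k^2.$$

Put $h(j)=\binom j2-g(j)$. Since $(Z,\sigma_T)=Y_{K^+\setminus T}$, we have $H(\sigma_T\mid Z)=h(D)-h(D-k)$. The same formula applies to $T'$ and, with $2k$ in place of $k$, to $T\cup T'$. Hence
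$$I(\sigma_T;\sigma_{T'}\mid Z)=h(D)-2h(D-k)+h(D-2k)=k^2(1+\gamma_k),$$
where
$$\gamma_k=\frac{2g(D-k)-g(D)-g(D-2k)}{k^2}.$$
So (3) gives $\Phi(2k,l)\ge2\Phi(k,l)-k^2(\delta+\gamma_k)$. Apply this with $l=2k$ and with $l=k$, using $\Phi(k,2k)=\Phi(2k,k)$. For $4k\le|K|$ we get
$$\frac{\Phi(k,k)}{k^2}\le\frac{\Phi(2k,2k)}{(2k)^2}+\frac34(\delta+\gamma_k).\tag{4}$$

Let $k_0$ be the power of two in $(d/4,d/2]$. Iterating (4) and then using (2),
$$\Phi(1,1)\le16\delta+\frac34\sum_{k}(\delta+\gamma_k),\tag{5}$$
where $k$ ranges over the powers of two below $k_0$.

*Step 3: choosing $D$.* Take $D=4d+2-i-i'$, with $i,i'$ independent and uniform in $\{0,\dots,d-1\}$. Write $\nabla_kf(j)=f(j)-f(j-k)$. Then
$$\sum_{i=0}^{d-1}\nabla_kf(j-i)=\sum_{i=0}^{k-1}\nabla_df(j-i).$$
Using this identity twice gives
$$\mathbb E\,\gamma_k=-\frac1{k^2d^2}\sum_{i,i'=0}^{k-1}\nabla_d^2\,g(4d+2-i-i')\le\delta,$$
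because $-\nabla_d^2g\le\delta d^2$ by Lemma 5(a). For some $D$, the right side of (5) is therefore at most $16\delta+\frac32\delta\log d\le18\delta\log d$. ∎

### The hybrid distributions

Fix disjoint *blocks* $B_1,\dots,B_N$, each consisting of $2d$ free vertices other than $u,v$. Fix a $d$-subset $C_a$ of each $B_a$.

For $a\in[N]$, let $X^*$ be the $(C_a\cup\{u,v\})$-resampling of $X$. Define
$$\alpha=X_e,\qquad\beta=X_e^*,\qquad W_f=\begin{cases}X_f^*&\text{if }v\in f,\\ X_f&\text{otherwise}\end{cases}\quad(f\in E\setminus\{e\}).$$
Let $\mu_a$ be the law of $(M,\alpha,\beta,W)$. All the $\mu_a$ live on the same finite product space.

For a set $S$ of coordinates, let $\mathrm{TV}_{-S}$ denote total variation distance after the coordinates in $S$ are discarded.

**Lemma 7.** Let $F\subseteq E\setminus\{e\}$ and $O=E\setminus(F\cup\{e\})$.

(a) If $F\supseteq\binom{C_a\cup\{v\}}2$, then under $\mu_a$ the triple $(M,W_O,\alpha)$ has the law of $(M,X_O,X_e)$.

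(b) If $F\supseteq\binom{C_a\cup\{u\}}2$, then under $\mu_a$ the triple $(M,W_O,\beta)$ has the law of $(M,X_O,X_e)$.

(c) $\mu_a(\alpha=\beta)\le\frac12+\delta$.

(d) For all $a,b$, with $S_{ab}=\binom{B_a\cup B_b}2$, we have $\mathrm{TV}_{-S_{ab}}(\mu_a,\mu_b)\le6\sqrt{\delta\log d}$.

*Proof.* In case (a) we have $W_O=X_O$. In case (b) we have $W_O=X_O^*$.

For (c), let $K=C_a\cup\{u,v\}$ and $p=\Pr[X_e=1\mid Y_K]$. Pinsker's inequality and Lemma 5(b) give
$$\mu_a(\alpha=\beta)=\tfrac12+2\,\mathbb E(p-\tfrac12)^2\le\tfrac12+1-H(X_e\mid Y_K)\le\tfrac12+\delta.$$

For (d), assume $a\ne b$. Choose a set $K^+$ of the size $D$ given by Lemma 6, with
$$C_a\cup C_b\cup\{u,v\}\subseteq K^+\subseteq B_a\cup B_b\cup\{u,v\}.$$
Discard the coordinates in $\binom{K^+\setminus\{u,v\}}2$, which is a subset of $S_{ab}$. What remains of a sample from $\mu_a$ is exactly $(Y_{K^+},\sigma_{\{u\}},\sigma^*_{\{v\}})$.

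Compare this with the following reference law. Sample $Y_{K^+}$. Then sample the stars of $u$ and of $v$ in $K^+$ independently, each from its conditional law under $X$, and each with its own value for $e$. By Lemma 6 and Pinsker's inequality, the two laws are within $3\sqrt{\delta\log d}$. The reference law depends only on $K^+$, so the same bound holds for $\mu_b$. The triangle inequality finishes the proof. ∎

## 5. A transport lemma

This section concerns arbitrary distributions on a finite product space $\Omega$. For a tuple $A\in[N]^w$, write $\mu_A=\frac1w\sum_{a\in A}\mu_a$. Sums over tuples count multiplicity.

**Lemma 8.** There is an absolute constant $c_0$ with the following property. Let $\mu_1,\dots,\mu_N$ be distributions on $\Omega$. Let $S_{ab}=S_{ba}$ be sets of coordinates such that
$$\mathrm{TV}_{-S_{ab}}(\mu_a,\mu_b)\le\varepsilon\qquad\text{for all }a,b\in[N].$$
Let $L$ be a power of two, and suppose $1\le w\le L$ and $N\ge4Lw$. Then there are tuples $A_0,\dots,A_L\in[N]^w$, with all $(L+1)w$ entries distinct, such that
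$$\mathrm{TV}_{-S}(\mu_{A_0},\mu_{A_L})\le c_0\Big(\varepsilon+\frac1{\sqrt w}+\frac{\sqrt L}w\Big),\qquad\text{where }S=\bigcup_{i<L}\ \bigcup_{a\in A_i,\,b\in A_{i+1}}S_{ab}.$$

Note that $\varepsilon$ is not multiplied by any function of $L$.

Call a matrix indexed by $\Omega\times\Omega$ *$S$-local* if its $(x,y)$ entry vanishes unless $x$ and $y$ agree outside $S$. Sums and products of $S$-local matrices are $S$-local. Unmarked norms are Euclidean, and all implicit constants are absolute.

### Step 1: partial couplings

If $x$ and $y$ have the same restriction $z$ outside $S_{ab}$, set
$$J_{ab}(x,y)=\min\{\mu_a(z),\mu_b(z)\}\,\mu_a(x\mid z)\,\mu_b(y\mid z).$$
All other entries are zero. Then $J_{ab}$ is $S_{ab}$-local and $J_{ba}=J_{ab}^{\mathsf T}$. Row $x$ has sum at most $\mu_a(x)$, and the total mass is at least $1-\varepsilon$. Put
$$\nu_a(x)=\frac1N\sum_{b,y}J_{ab}(x,y).$$

We now prune these matrices, updating $\nu$ as we go. While some undeleted pair $(a,x)$ has $\nu_a(x)<\mu_a(x)/4$, delete it: for every $b$, set row $x$ of $J_{ab}$ and column $x$ of $J_{ba}$ to zero.

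Such a deletion decreases $\Theta=\frac1N\sum_a\|\nu_a\|_1$ by at most $2\nu_a(x)/N\le\mu_a(x)/(2N)$. Let $p$ be the sum of $\mu_a(x)/N$ over all deleted pairs. At the end,
$$1-\varepsilon-p/2\le\Theta\le1-p.$$
Hence $p\le2\varepsilon$ and $\Theta\ge1-2\varepsilon$. The pruned matrices therefore satisfy
$$\nu_a\le\mu_a,\qquad\frac1N\sum_a\|\mu_a-\nu_a\|_1\le2\varepsilon,\qquad\sum_yJ_{ab}(x,y)\le4\nu_a(x).\tag{6}$$

### Step 2: balancing

Averaging the $J_{ab}$ over two random tuples leaves relative errors of order $w^{-1/2}$ in the row sums. One round of matrix scaling reduces the part of the error that depends on the other tuple to order $1/w$.

**Claim 9.** There are nonnegative measures $\lambda_A$ of mass at most 2, and nonnegative matrices $\Pi_{AA'}=\Pi_{A'A}^{\mathsf T}$, with the following properties. The matrix $\Pi_{AA'}$ is $\bigcup_{a\in A,b\in A'}S_{ab}$-local. If $r_{AA'}$ is its vector of row sums, then for independent uniform $A,A'\in[N]^w$,
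$$\mathbb E\big\|\sqrt{r_{AA'}}-\sqrt{\lambda_A}\big\|^2=O(w^{-2}),\qquad\mathbb E\|\lambda_A-\mu_A\|_1=O(\varepsilon+w^{-1/2}).\tag{7}$$

*Proof.* Call $\omega=(a,x)$ *live* if $\nu_a(x)>0$. If $J_{ab}(x,y)>0$, then both $(a,x)$ and $(b,y)$ are live. We omit all other pairs from the sums below. For live $\omega=(a,x)$, define
$$p_\omega(b,y)=\frac{J_{ab}(x,y)}{\nu_a(x)},\qquad\xi_\omega(A)=\frac1w\sum_{b\in A}\sum_yp_\omega(b,y)-1,\qquad\phi_\omega(A)=\max\{0,1-\xi_\omega(A)\}.$$
Since $\xi\ge-1$, we have
$$0\le\phi\le2,\qquad|\phi-1|\le|\xi|,\qquad|\phi\cdot(1+\xi)-1|\le\xi^2.\tag{8}$$

By (6), the quantity $\sum_yp_\omega(b,y)$ lies in $[0,4]$. Its mean over uniform $b$ is 1. The fourth-moment bound for sums of bounded independent variables gives
$$\mathbb E\,\xi_\omega(A)^4=O(w^{-2}).\tag{9}$$
This remains true if one entry of $A$ is fixed, since one entry changes $\xi_\omega(A)$ by at most $4/w$.

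Define
$$\Pi_{AA'}(x,y)=\frac1{w^2}\sum_{a\in A}\sum_{b\in A'}\phi_{(a,x)}(A')\,J_{ab}(x,y)\,\phi_{(b,y)}(A).$$
The transpose and locality properties are immediate. To compute the row sums, put
$$\zeta_\omega(b)=\sum_yp_\omega(b,y)\big(\phi_{(b,y)}(A)-1\big),\qquad\hat\zeta_\omega=\frac1w\sum_{b\in A'}\zeta_\omega(b),\qquad\bar\zeta_\omega=\frac1N\sum_{b\in[N]}\zeta_\omega(b).$$
Then
$$r_{AA'}(x)=\frac1w\sum_{a\in A}\nu_a(x)\rho_{(a,x)},\qquad\text{where }\rho_\omega=\phi_\omega(A')\big(1+\xi_\omega(A')+\hat\zeta_\omega\big).$$
The quantity $\bar\zeta_\omega$ lies in $[-1,1]$ and does not depend on $A'$. We may therefore define
$$\lambda_A(x)=\frac1w\sum_{a\in A}\nu_a(x)\bar\rho_{(a,x)},\qquad\text{where }\bar\rho_\omega=\max\{\tfrac12,\,1+\bar\zeta_\omega\}.$$
This measure has mass at most 2. Also $|\bar\rho_\omega-1|\le|\bar\zeta_\omega|$ and $|\bar\rho_\omega-1-\bar\zeta_\omega|\le\bar\zeta_\omega^2$.

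Fix a position in $A$, condition on its entry being $a$, and fix a live $\omega=(a,x)$. Drop the subscript $\omega$, and let $\xi,\phi$ denote the values at $A'$. We have
$$\rho-(1+\bar\zeta)=\big[\phi\cdot(1+\xi)-1\big]+\phi\cdot(\hat\zeta-\bar\zeta)+(\phi-1)\bar\zeta.$$
By (8),
$$|\rho-\bar\rho|\le2\xi^2+2\bar\zeta^2+2|\hat\zeta-\bar\zeta|.\tag{10}$$

Minkowski's inequality, (8) and (9) give $\mathbb E\,\zeta(b)^4=O(w^{-2})$ for every fixed $b$. Hence $\mathbb E\,\bar\zeta^4=O(w^{-2})$ as well. Given $A$, the variable $\hat\zeta$ is an average of $w$ independent samples with mean $\bar\zeta$, so
$$\mathbb E(\hat\zeta-\bar\zeta)^2\le\frac1{wN}\sum_b\mathbb E\,\zeta(b)^2=O(w^{-2}).$$
Thus (10) gives $\mathbb E(\rho-\bar\rho)^2=O(w^{-2})$, uniformly in $a$ and $x$.

By the reverse triangle inequality in $\mathbb R^w$, and because $\bar\rho\ge\frac12$,
$$\Big(\sqrt{r_{AA'}(x)}-\sqrt{\lambda_A(x)}\Big)^2\le\frac1w\sum_{a\in A}\nu_a(x)\Big(\sqrt{\rho_{(a,x)}}-\sqrt{\bar\rho_{(a,x)}}\Big)^2\le\frac2w\sum_{a\in A}\nu_a(x)\big(\rho_{(a,x)}-\bar\rho_{(a,x)}\big)^2.$$
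Sum over $x$ and take expectations, conditioning each term on its own entry of $A$. This proves the first bound in (7). The second follows from (6) and $\mathbb E|\bar\rho-1|=O(w^{-1/2})$. ∎

Since $N\ge4w^2$, the $2w$ entries of $A,A'$ are all distinct with probability at least $1/2$. So (7) remains true conditioned on this event.

### Step 3: squared errors add along a path

Put $\psi_A=\sqrt{\lambda_A}$, and define
$$T_{AA'}(x,y)=\frac{\Pi_{AA'}(x,y)}{\sqrt{r_{AA'}(x)\,r_{A'A}(y)}},$$
with $0/0=0$. Then $T_{A'A}=T_{AA'}^{\mathsf T}$. By Cauchy–Schwarz, $T_{AA'}$ has operator norm at most 1.

For a sequence $A_0,\dots,A_\ell$, let $T=T_{A_0A_1}\cdots T_{A_{\ell-1}A_\ell}$. Define the *energy* of the sequence to be
$$\mathcal Q=\|\psi_{A_0}\|^2+\|\psi_{A_\ell}\|^2-2\langle\psi_{A_0},T\psi_{A_\ell}\rangle.$$
Since $T$ is a contraction,
$$\|\psi_{A_0}-T\psi_{A_\ell}\|^2\le\mathcal Q,\qquad\|T^{\mathsf T}\psi_{A_0}-\psi_{A_\ell}\|^2\le\mathcal Q.\tag{11}$$
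Let $\eta(\ell)$ be the expected energy of a uniformly random such sequence with all entries distinct.

**Claim 10.** $\eta(L)=O(L/w^2)$.

*Proof.* First take $\ell=1$. The quadratic form
$$(f,f')\mapsto\|f\|^2+\|f'\|^2-2\langle f,T_{AA'}f'\rangle$$
is positive semidefinite and vanishes at $(\sqrt{r_{AA'}},\sqrt{r_{A'A}})$. Subtracting this vector from the argument therefore leaves the value unchanged. It follows that
$$\mathcal Q\le2\|\psi_A-\sqrt{r_{AA'}}\|^2+2\|\psi_{A'}-\sqrt{r_{A'A}}\|^2.$$
By (7), $\eta(1)=O(w^{-2})$.

Now let $\ell\le L/2$ be a power of two, and put $k=2L/\ell$. Sample a central tuple $A$ and $k$ *arms*, each a sequence of $\ell$ tuples, uniformly subject to all $(2L+1)w\le N$ entries being distinct. If arm $i$ is $A_1,\dots,A_\ell$, let $\mathcal Q_i$ be the energy of $A,A_1,\dots,A_\ell$, and put
$$\theta_i=\psi_A-T_{AA_1}\cdots T_{A_{\ell-1}A_\ell}\psi_{A_\ell}.$$

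Consider the sequence that comes in along arm 1, passes through $A$, and leaves along arm 2. Expanding the inner products shows that its energy is exactly
$$\mathcal Q_1+\mathcal Q_2-2\langle\theta_1,\theta_2\rangle.$$
The $\theta_i$ are exchangeable, and $\mathbb E\|\sum_i\theta_i\|^2\ge0$. Together with (11), this gives
$$-\mathbb E\langle\theta_1,\theta_2\rangle\le\frac{\mathbb E\|\theta_1\|^2}{k-1}\le\frac\ell L\,\eta(\ell).$$
Hence $\eta(2\ell)\le2(1+\ell/L)\,\eta(\ell)$. The values $\ell/L$ sum to less than 1 over $\ell=1,2,4,\dots,L/2$. Therefore $\eta(L)\le3L\,\eta(1)$. ∎

### Step 4: back to total variation

Take a uniformly random sequence $A_0,\dots,A_L$ with all entries distinct. Its operator $T$ is $S$-local. So $T$ commutes with multiplication by any function $f:\Omega\to[0,1]$ that depends only on the coordinates outside $S$. Consequently,
$$\lambda_{A_0}(f)-\lambda_{A_L}(f)=\langle f\psi_{A_0},\ \psi_{A_0}-T\psi_{A_L}\rangle+\langle T^{\mathsf T}\psi_{A_0}-\psi_{A_L},\ f\psi_{A_L}\rangle.$$
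By (11) and $\|\psi_A\|^2\le2$, the absolute value of this expression is at most $\sqrt{8\mathcal Q}$. Thus
$$\mathrm{TV}_{-S}(\mu_{A_0},\mu_{A_L})\le\|\mu_{A_0}-\lambda_{A_0}\|_1+\|\mu_{A_L}-\lambda_{A_L}\|_1+\sqrt{8\mathcal Q}.$$
By (7), Claim 10 and Jensen's inequality, the right side has expectation $O(\varepsilon+w^{-1/2}+\sqrt L/w)$. Some sequence attains this bound, which proves Lemma 8. ∎

## 6. Proof of Theorem 1

**Parameters.** Choose an absolute constant $c_1\ge1$ with $c_0(c_1^{-1/2}+c_1^{-1})\le0.1$. Let $L$ be the least power of two that is at least $\max\{3t,4c_1^2\}$. Put
$$w=\lceil c_1\sqrt L\rceil,\qquad N=4Lw,\qquad d=\lfloor c_2\kappa\rfloor,$$
where $c_2>0$ is a sufficiently small absolute constant. Then $w\le L$ and $L=\Theta(t)$.

If $d<2$, then $\kappa=O(1)$ and the bound $s=\Omega(n)$ suffices. So assume $d\ge2$. The $N$ blocks, together with $u$ and $v$, need
$$2dN+2=O(dt^{3/2})=O(c_2n)$$
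vertices. For small $c_2$ this is at most $n/2$, so they fit among the free vertices. In particular $4d+2\le n/2$.

**The graph.** By Lemma 7(d), we may apply Lemma 8 to the hybrids $\mu_1,\dots,\mu_N$ with $\varepsilon=6\sqrt{\delta\log d}$. Let $A_0,\dots,A_L$ be the resulting tuples. Define
$$V_i=\bigcup_{a\in A_i}B_a,\qquad F=\binom{V_0\cup\{u\}}2\ \cup\ \bigcup_{i<L}\binom{V_i\cup V_{i+1}}2\ \cup\ \binom{V_L\cup\{v\}}2.$$
The set $F$ contains the set $S$ of Lemma 8, so
$$\mathrm{TV}_{-F}(\mu_{A_0},\mu_{A_L})\le6c_0\sqrt{\delta\log d}+0.1.\tag{12}$$

The layers $V_i$ are disjoint, so $u$ and $v$ are at distance $L+2>3t$ in $F$. Moreover,
$$|F|+|R|+3=O(Lw^2d^2+nd)=O(t^2d^2+nd).$$
This is at most $m$ for small $c_2$, because $\kappa\le\sqrt m/t$ and $\kappa\le m/n$.

Put $O=E\setminus(F\cup\{e\})$. Lemma 4 gives a function $\mathsf{dec}$ with
$$\Pr[\mathsf{dec}(M,X_O)=X_e]\ge0.9.$$

**Distinguishing the two ends.** Consider the event $\mathsf{dec}(M,W_O)=\alpha$. It does not depend on the coordinates in $F$.

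- Under $\mu_{A_L}$, it has probability at least $0.9$, by Lemma 7(a).
- Under $\mu_{A_0}$, the decoder outputs $\beta$ with probability at least $0.9$, by Lemma 7(b). By Lemma 7(c), the event therefore has probability at most $0.1+\frac12+\delta$.

Comparing these with (12), we get
$$0.3-\delta\le6c_0\sqrt{\delta\log d}+0.1.$$
Hence $\delta\log d=\Omega(1)$. Since $\delta=20s/(nd)$,
$$s=\Omega\Big(\frac{nd}{\log d}\Big)=\Omega\Big(\frac{n\kappa}{\log(2+\kappa)}\Big).$$
Together with $s=\Omega(n)$, this proves Theorem 1. ∎

## 7. Concluding remarks

The proofs use the memory bound at only one moment of the stream. They are therefore lower bounds on one-way communication between two players: Alice inserts a graph, and Bob deletes some of its edges and attaches the terminals.

Two questions remain open here. One is the exact power of $\log n$ for superconstant $t$. The other, raised in [FKN21], is whether stretch $n^{2/3-o(1)}$ is also necessary when each vertex sends an arbitrary polylogarithmic-size function of its final neighbourhood to a referee. Theorem 1 covers that model when the messages are linear.
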